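\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs,xspace}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem*{claim*}{Claim}

\newcommand{\Ss}{\mathscr{S}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\defbold}{\textbf}
\newcommand{\normal}{\trianglelefteq}
\newcommand{\inv}{^{-1}}
\newcommand{\triv}{\{1\}}

\begin{document}

\title[Growth of simple locally compact groups]{Dense normal subgroups and the growth of simple locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A dense normal subgroup of a compactly generated group contains generators for its Cayley--Abels graph, a fact also used by Reid and Wesolek in \textit{Dense normal subgroups and chief factors in locally compact groups}. We make this fact quantitative for simple groups, and we deduce that every non-discrete, compactly generated, topologically simple, totally disconnected locally compact group has exponential growth.

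Consequently, every non-compact totally disconnected locally compact group of subexponential growth has an infinite discrete quotient. Moreover, in a finitely generated just infinite group of intermediate growth, every commensurated subgroup is finite or of finite index.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An infinite finitely generated simple group cannot have polynomial growth, by Gromov's theorem. It can have intermediate growth, as Nekrashevych discovered \cite{N18}. A non-compact connected simple Lie group, on the other hand, always has exponential growth. Between these two settings lies the class $\Ss$ of non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups. The present article shows that the groups in $\Ss$ behave like the Lie groups.

Throughout, \tdlc stands for ``totally disconnected locally compact.''

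\subsection{Growth of simple groups}

A compactly generated locally compact group has \defbold{exponential growth} if the Haar measure of $\Sigma^r$ grows exponentially with $r$, where $\Sigma$ is a compact symmetric generating neighborhood of the identity. Otherwise it has \defbold{subexponential growth}.

\begin{thm}[See Theorem~\ref{thm:main}]\label{thm:intro_main}
Every group in $\Ss$ has exponential growth.
\end{thm}

Whether a group in $\Ss$ can have subexponential growth is the common case of two problems in the list of Caprace and Monod. The first asks if a group in $\Ss$ can be amenable \cite[Problem 5.8]{CM18}. The second, due to Wesolek, asks if every \tdlc group of subexponential growth is elementary \cite[Problem 9.7]{CM18}; no group in $\Ss$ is elementary. Theorem~\ref{thm:intro_main} settles the common case. It does not settle either problem in full, and Question~\ref{qu:remaining} records what is left of the second.

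Exponential growth was known under additional hypotheses. Caprace, Reid and Willis \cite{CRW17} proved that a group in $\Ss$ with non-trivial centralizer lattice is non-amenable, and M\"oller's formula for the scale \cite{M02} gives exponential growth whenever some element has scale greater than one. Polynomial growth is excluded by the theorems of Trofimov \cite{T85} and Losert \cite{L87}, which produce a compact open normal subgroup. That route is closed for intermediate growth, since Cornulier \cite{C19} has constructed \tdlc groups of intermediate growth with no compact open normal subgroup.

\subsection{Dense normal subgroups and local growth}

Our first step resembles an argument of Reid and Wesolek. They transfer compact generation from a group to a dense normal subgroup by choosing the generators of a Cayley--Abels graph inside that subgroup; see \cite[Proposition 2.2 and Theorem 5.1]{RW}. We make a similar choice in the dense normal subgroup generated by one element $u$ of a simple group, and we keep track of the cost. Boundedly many conjugates of $u$ suffice, and the conjugating elements have length at most linear in the radius of the ball fixed by $u$ (Proposition~\ref{prop:generation}).

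How we use this estimate depends on the following function.

\begin{defn}
Let $U$ be a vertex stabilizer in a Cayley--Abels graph for a \tdlc group, and let $U_r$ be the pointwise stabilizer of the ball of radius $r$ about that vertex. The \defbold{local growth} is the function $F(r):=\log|U:U_r|$.
\end{defn}

The local growth is linear for $\mathrm{PSL}_2(\mathbb{Q}_p)$, and it is exponential for the automorphism group of a regular tree of degree at least three. Slow local growth forces $U$ to have large orbits.

\begin{thm}[See Theorem~\ref{thm:slow}]\label{thm:intro_slow}
Suppose that $G\in\Ss$ and that there is $\alpha$ with $F(r)\le r^{\alpha}$ for infinitely many $r$. Then the size of the largest $U$-orbit in the ball of radius $r$ grows exponentially with $r$.
\end{thm}

The main step is a quantitative form of the theorem of \cite{CRW17} that a group in $\Ss$ has no non-trivial abelian subgroup with open normalizer.

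Fast local growth is instead detected by the random walk.

\begin{thm}[See Theorem~\ref{thm:fast}]\label{thm:intro_fast}
Suppose that $G\in\Ss$ and that there is $\alpha>2$ with $F(r)\ge r^{\alpha}$ for all large $r$. Then the Cayley--Abels graph admits a non-constant bounded harmonic function.
\end{thm}

The proof carries several arguments about random walks from sets of vertices over to normal subgroups of $U$. Boundary behavior is obtained from stabilization along the path, as in the work of Kaimanovich--Vershik \cite{KV83} and Erschler \cite{E04}. Simplicity supplies an isoperimetric inequality modelled on that of Coulhon and Saloff-Coste \cite{CSC93}. We then follow the level set argument of Lyons, Morris and Schramm \cite{LMS08} for Thomassen's transience criterion \cite{T92}. Our level sets are minimizers of a submodular function on subgroups, a device in the spirit of Chermak and Delgado \cite{CD89}.

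\subsection{Groups of subexponential growth}

Combining Theorem~\ref{thm:intro_main} with the essentially chief series gives a weak form of the Trofimov--Losert theorem which survives Cornulier's examples.

\begin{cor}[See Corollaries~\ref{cor:chief} and \ref{cor:quotient}]
Let $G$ be a compactly generated \tdlc group of subexponential growth.
\begin{enumerate}[(1)]
\item Every compactly generated chief factor of $G$ is compact or discrete.
\item If $G$ is not compact, then $G$ has an infinite discrete quotient.
\end{enumerate}
\end{cor}

There is also a consequence for discrete groups. A subgroup $\Delta\le\Gamma$ is \defbold{commensurated} if $\Delta\cap g\Delta g\inv$ has finite index in $\Delta$ for all $g\in\Gamma$. An infinite group is \defbold{just infinite} if all of its proper quotients are finite.

\begin{cor}[See Corollary~\ref{cor:commensurated}]
If $\Gamma$ is a finitely generated just infinite group of subexponential growth, then every commensurated subgroup of $\Gamma$ is finite or of finite index.
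\end{cor}

The same conclusion was obtained by Wesolek \cite{W17} for finitely generated just infinite branch groups, and by Caprace and Le Boudec \cite{CLB23} for further groups with micro-supported actions. Here no action is assumed.

\section{Preliminaries}

\subsection{Notations and definitions}

Logarithms are to base $2$. We write $[a,b]:=aba\inv b\inv$, and $\gamma_1(M)=M\ge\gamma_2(M)\ge\dots$ is the lower central series of $M$. For subgroups $A,B,C$ of a group, we often use the inequality
\begin{equation}\label{eq:triangle}
|A:A\cap C|\le |A:A\cap B|\,|B:B\cap C|.
\end{equation}

Two classical facts about nilpotent groups are needed.

\begin{fact}[See {\cite[Kapitel III, \S4 and \S7]{H67}}]\label{fact:nilpotent}\leavevmode
\begin{enumerate}[(1)]
\item \textup{(Fitting)} A product of $m$ nilpotent normal subgroups, each of class at most $c$, is nilpotent of class at most $mc$.
\item \textup{(P. Hall)} A finite $p$-group whose $i$-th derived subgroup is non-trivial has order at least $p^{2^i}$.
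\end{enumerate}
\end{fact}

\subsection{Generalities on Cayley--Abels graphs}

Let $G$ be a compactly generated \tdlc group. Fix a compact open subgroup $U$ and a compact symmetric generating set $\Sigma$ with $U\subseteq\Sigma=U\Sigma U$. Write $|g|$ for the word length of $g$ with respect to $\Sigma$, and put $d:=|\Sigma/U|$.

The \defbold{Cayley--Abels graph} has vertex set $G/U$, and $gU$ is adjacent to $hU$ when $g\inv h\in\Sigma\setminus U$. The ball of radius $r$ about the vertex $U$ has $\beta(r):=|\Sigma^rU/U|$ vertices, so $G$ has exponential growth exactly when $\beta$ does. Set
\[
\ell(g):=\log|U:U\cap gUg\inv|.
\]
This is the logarithm of the size of the $U$-orbit of $gU$, hence
\begin{equation}\label{eq:ell}
\ell(g)\le\log\beta(|g|)\le |g|\log d.
\end{equation}
By \eqref{eq:triangle}, we have $\ell(gh)\le\ell(g)+\ell(h)$.

A \defbold{transversal} is a set of representatives for the $d$ cosets in $\Sigma/U$. These cosets are open, so every dense subgroup of $G$ contains a transversal.

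\begin{lem}\label{lem:transversal}\leavevmode
\begin{enumerate}[(1)]
\item If $S$ is a transversal, then $\Sigma^r=S^rU$ for all $r\ge1$.
\item Suppose that $G$ has subexponential growth and that $L\normal K\le G$ are closed subgroups. If $K/L$ is compactly generated, then it has subexponential growth.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (1) follows by induction from $\Sigma^{r+1}=SU\Sigma^r=S\Sigma^r$. For (2), choose a compactly generated open subgroup $H$ of $K$ that maps onto $K/L$. The map $H/(H\cap U)\to G/U$ is injective and Lipschitz, so $H$ has subexponential growth. Balls in a Cayley--Abels graph for $H$ map onto balls in a Cayley--Abels graph for $K/L$.
\end{proof}

For $r\ge0$, put $U_r:=\bigcap_{|g|\le r}gUg\inv$, and for $r<0$, put $U_r:=U$. These are open normal subgroups of $U$, and
\begin{equation}\label{eq:shift}
gU_{r+|g|}g\inv\le U_r\qquad(r\ge0).
\end{equation}
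The \defbold{depth} of a subset $X\subseteq U$ is $\nu(X):=\sup\{r\ge0\mid X\subseteq U_r\}$.

The \defbold{interior} of a closed normal subgroup $Z$ of $U$ is
\[
Z^-:=\bigcap_{s\in\Sigma}sZs\inv.
\]
It is enough to let $s$ run over a transversal. The group $Z^-$ is normal in $U$ and is contained in $Z$, and $U_r^-=U_{r+1}$ for $r\ge0$.

\textit{From here to the end of Section~\ref{sec:fast}, we assume that $G\in\Ss$.} Constants may depend on $G$, $U$, $\Sigma$ and the Sylow subgroup fixed below.

The group $G$ is neither compact nor abelian, so it is unimodular and has no non-trivial compact normal subgroup. In particular $\bigcap_rU_r=\triv$. The $U_r$ thus form a base of identity neighborhoods, and $G$ is second countable. Finally, if $Z^-=Z$, then $\Sigma$ normalizes $Z$. Therefore,
\begin{equation}\label{eq:interior}
Z^-\neq Z\quad\text{for every non-trivial closed }Z\normal U.
\end{equation}

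\subsection{Sylow subgroups}

Each quotient $U_r/U_{r+1}$ embeds in a product of symmetric groups of degree $d$, so only finitely many primes divide the order of $U$. Since $U$ is infinite, we may fix a prime $p$ and an infinite Sylow pro-$p$ subgroup $P$ of $U$. Put
\[
f(r):=\log|P:P\cap U_r|\quad\text{and}\quad\lambda(g):=\log|P:P\cap gPg\inv|\in[0,\infty].
\]
Note that $f\le F$. The density statement in the next lemma is due to Reid \cite{R13}.

\begin{lem}\label{lem:sylow}\leavevmode
\begin{enumerate}[(1)]
\item For all $r\ge0$, we have $f(r+1)\ge f(r)+1$.
\item For all $g,h\in G$, we have $\lambda(gh)\le\lambda(g)+\lambda(h)$ and $\lambda(g\inv)=\lambda(g)$.
\item The subgroup $D:=\{g\in G\mid\lambda(g)<\infty\}$ is dense in $G$.
\item If $X\subseteq U$ has finite depth $k$, then there is $g\in G$ with $|g|\le k+1$ such that
\[
g\inv Xg\subseteq U,\quad g\inv Xg\nsubseteq U_1,\quad\text{and}\quad P\cap gUg\inv\le gPg\inv.
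\]
In particular, $\lambda(g)\le\ell(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), suppose that $P\cap U_r\le U_{r+1}$. By Sylow's theorem, every pro-$p$ subgroup of $U_r$ then lies in $U_{r+1}$, and so lies in $sU_rs\inv$ for all $s\in\Sigma$. The closed subgroup $Z$ generated by the pro-$p$ subgroups of $U_r$ thus satisfies $Z^-=Z$. It is non-trivial since $P$ is infinite, and this contradicts \eqref{eq:interior}.

The inequality in (2) is an instance of \eqref{eq:triangle}. For the equality, put $Q:=P\cap gPg\inv$ and $W:=U\cap gUg\inv$. As supernatural numbers, $|P:Q|$ is the $p$-part of $|U:W|\,|W:Q|$, and $|gPg\inv:Q|$ is the $p$-part of $|gUg\inv:W|\,|W:Q|$. These agree because $G$ is unimodular.

Now take $h\in G$ and an open normal subgroup $V$ of $U$. The group $P\cap V$ is a Sylow subgroup of $V$, so there is $v\in V$ with $h\inv Ph\cap V\le vPv\inv$. Setting $g:=hv$, we have
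\[
P\cap gVg\inv\le gPg\inv.
\]
Hence $g\in hV\cap D$, which proves (3). For (4), note that $U_{k+1}=\bigcap_{|h|\le k}hU_1h\inv$. There is thus $h$ with $|h|\le k$ such that $h\inv Xh$ lies in $U$ but not in $U_1$. We adjust $h$ as above, taking $V=U$.
\end{proof}

\section{Dense normal subgroups}

Every non-trivial element of $G$ normally generates a dense subgroup, and that subgroup contains a transversal. We here bound the cost of producing such a transversal, and we derive two inequalities from the bound.

\subsection{Uniform normal generation}

\begin{lem}\label{lem:uniform}
There are a finite set $T\subseteq D$ and an integer $c$ such that for every $u\in U\setminus U_1$, some transversal consists of products of at most $c$ elements $hu^{\pm1}h\inv$ with $h\in T$.
\end{lem}

\begin{proof}
Fix $u\in U\setminus U_1$. The $D$-conjugates of $u$ generate a subgroup whose closure is normal in $G$, so this subgroup is dense and contains a transversal. Write each member of the transversal as a product of $D$-conjugates of $u^{\pm1}$. The cosets of $U$ are open, so the same expressions give a transversal when $u$ is replaced by any sufficiently close element. The lemma follows since $U\setminus U_1$ is compact.
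\end{proof}

An element that nearly commutes with a transversal is pushed into interiors.

\begin{lem}\label{lem:cut}
Let $S$ be a transversal and $Z$ a closed normal subgroup of $U$. Suppose that $v\in U$ satisfies $s\inv vs\in vZ$ for all $s\in S$.
\begin{enumerate}[(1)]
\item If $Y$ is a closed normal subgroup of $U$ containing $Z$ and $v$, then $v\in Y^-$.
\item If $Z\le U_r$, then $v\in U_r$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), we have $s\inv vs\in Y$ for all $s\in S$, so $v\in Y^-$. For (2), apply (1) to $U_0,U_1,\dots,U_{r-1}$ in turn.
\end{proof}

\begin{prop}\label{prop:generation}
There are positive integers $n$ and $\kappa$ with the following property. For every integer $w\ge1$ and every $u\in U\setminus U_w$, there are $g_1,\dots,g_n\in G$ such that, with $u_q:=g_qug_q\inv$, the following hold:
\begin{enumerate}[(1)]
\item $|g_q|\le\kappa w$, $\lambda(g_q)\le\kappa w$ and $|u_q|\le\kappa$ for all $q$;
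\item some transversal consists of words of length at most $\kappa$ in the $u_q^{\pm1}$;
\item if $v\in U$ and $[u,g_q\inv vg_q]\in U_r$ for all $q$, then $v\in U_{r-\kappa w}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T=\{h_1,\dots,h_n\}$ be given by Lemma~\ref{lem:uniform}. By Lemma~\ref{lem:sylow}(4) and \eqref{eq:ell}, there is $g$ with $|g|\le w$ and $\lambda(g)\le w\log d$ such that $g\inv ug\in U\setminus U_1$. The elements $g_q:=h_qg\inv$ then satisfy (1) and (2) with some constant $k$ in place of $\kappa$.

Set $\kappa:=k+k^2$. In proving (3), we may assume that $r\ge\kappa w$. By \eqref{eq:shift}, each $[u_q,v]$ lies in $U_{r-kw}$. Let $s$ belong to the transversal in (2). The identities
\[
[ab,v]=a[b,v]a\inv[a,v]\quad\text{and}\quad[a\inv,v]=a\inv[a,v]\inv a
\]
express $[s\inv,v]$ as a product of conjugates of the $[u_q,v]^{\pm1}$ by elements of length at most $k^2$. Hence $s\inv vs\in vU_{r-\kappa w}$, and Lemma~\ref{lem:cut}(2) gives (3).
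\end{proof}

\subsection{An isoperimetric inequality}

For an open normal subgroup $Z$ of $U$, define the \defbold{boundary} of $Z$ to be
\[
\partial(Z):=\log|Z:Z^-|.
\]
By \eqref{eq:interior}, we have $\partial(Z)\ge1$. The next result says that if $Z$ has small depth and small boundary, then some transversal centralizes a large part of $U/Z$.

\begin{prop}\label{prop:isoperimetric}
There is a constant $\kappa_0$ with the following property. For every open normal subgroup $Z$ of $U$ with $\nu(Z)\ge1$, there is a subgroup $C\le U$ such that
\begin{enumerate}[(1)]
\item $\log|U:C|\le\kappa_0\,\nu(Z)\,\partial(Z)$;
\item $C\le U_{\nu(Z)}$; and
\item $C\cap Y\le Y^-$ for every normal subgroup $Y$ of $U$ that contains $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
For $g\in G$, define
\[
E(g):=\{v\in U\mid gvg\inv\in vZ\}\quad\text{and}\quad\rho(g):=\log|U:E(g)|.
\]
The set $E(g)$ is an open subgroup of $U$, and $E(g\inv)=gE(g)g\inv$. Unimodularity thus gives $\rho(g\inv)=\rho(g)$. Moreover, $E(gh)$ contains $E(h)\cap h\inv E(g)h$. This intersection has index at most $|U:E(g)|$ in $E(h)$, because $hE(h)h\inv\le U$. Therefore $\rho(gh)\le\rho(g)+\rho(h)$.

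Put $w:=\nu(Z)+1$, choose $u\in Z\setminus U_w$, and let $g_q$ and $u_q$ be given by Proposition~\ref{prop:generation}. Fix $q$ and set
\[
Z':=g_qZg_q\inv\quad\text{and}\quad W:=U\cap g_qUg_q\inv\cap u_q\inv Uu_q.
\]
The group $Z'$ contains $u_q$ and is normalized by $W$, so $[u_q,v]\in U\cap Z'$ for all $v\in W$. For $v,v'\in W$, we have $[u_q,v]Z=[u_q,v']Z$ exactly when $v\inv v'\in E(u_q)$. It follows that
\[
|W:W\cap E(u_q)|\le|Z':Z'\cap Z|.
\]
Writing $g_q$ as a product of elements of $\Sigma$ and applying \eqref{eq:triangle}, we see that $\log|Z':Z'\cap Z|\le|g_q|\partial(Z)$. Hence,
\[
\rho(u_q)\le\ell(g_q)+\ell(u_q\inv)+|g_q|\partial(Z)\le\kappa w\,(2\log d+\partial(Z)).
\]

Let $S$ be the transversal of Proposition~\ref{prop:generation}(2), and put $C:=\bigcap_{s\in S}E(s\inv)$. Then $\log|U:C|\le d\kappa\max_q\rho(u_q)$. This gives (1), since $w\le2\nu(Z)$ and $\partial(Z)\ge1$. Claims (2) and (3) follow from Lemma~\ref{lem:cut}.
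\end{proof}

\section{Slow local growth}\label{sec:slow}

Suppose that the orbits of $U$ are small. Each term of the derived series of $P$ can then be conjugated out of $U_1$ while keeping a large normalizer. We show that such a subgroup is far from abelian, so the derived series descends slowly. Hall's inequality then forces $f$ to be large.

\subsection{Subgroups with large normalizer}

For $M\le P$, put $\delta_r(M):=\log|MU_r/U_r|$. Thus $\delta_r(M)\le f(r)$, and for $0\le r'\le r$,
\begin{equation}\label{eq:delta}
\delta_r(M)-\delta_{r'}(M)\le f(r)-f(r').
\end{equation}
Let $n$ and $\kappa$ be as in Proposition~\ref{prop:generation}, and set $\kappa_1:=n((n+1)(\kappa+1)+\kappa)$.

\begin{lem}\label{lem:class}
Suppose that $M\normal B\le P$, that $w\ge1$ is an integer with $\log|P:B|\le w$, and that $u\in U\setminus U_w$. Let $g_1,\dots,g_n$ be given by Proposition~\ref{prop:generation}, put $g_0:=1$, and define
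\[
B':=\bigcap_{q=0}^ng_q\inv Bg_q\quad\text{and}\quad M':=\prod_{q=0}^n\left(B'\cap g_q\inv Mg_q\right).
\]
Then $M'\normal B'\le B$ and $\log|P:B'|\le\kappa_1w$. Furthermore, if $u$ has exactly $m$ conjugates under $M'$ in $U/U_r$, then
\[
n\log m\ge\delta_{r-\kappa_1w}(M)-\kappa_1w.
\]
\end{lem}

\begin{proof}
Each factor of $M'$ is normal in $B'$. For any $A\le P$ and $g\in G$, inequality \eqref{eq:triangle} gives
\[
\log|P:P\cap gAg\inv|\le\lambda(g)+\log|P:A|.
\]
Hence $\log|P:B'|\le(n+1)(\kappa+1)w$. For the same reason, the group
\[
A:=M\cap\bigcap_{q=1}^ng_qB'g_q\inv
\]
satisfies $\log|M:A|\le\kappa_1w$.

For $v\in A$, the $n$ elements $g_q\inv vg_q$ lie in $M'$. Conjugating $u$ by them gives one of at most $m^n$ tuples in $(U/U_r)^n$. If $v$ and $v'$ give the same tuple, then Proposition~\ref{prop:generation}(3) shows that $v\inv v'\in U_{r-\kappa w}\le U_{r-\kappa_1w}$. Therefore $\delta_{r-\kappa_1w}(A)\le n\log m$, and the lemma follows.
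\end{proof}

\begin{prop}\label{prop:nonabelian}
For every $\alpha>0$, there is an integer $\Lambda\ge2$ with the following property. Let $t\ge1$ be an integer such that $f(\Lambda t)\le\Lambda^{\alpha}f(t)$, and suppose that $K\normal B\le P$ with $\log|P:B|\le t$ and $K\nleq U_1$. Then $[K,K]\nleq U_{\Lambda t}$.
\end{prop}

\begin{proof}
We first fix the constants. Put $N:=8n^2$ and $\eta:=1/N$. Define $L_N:=0$ and $L_i:=(n+1)^i(L_{i+1}+2)$ for $0\le i<N$, and put $J:=L_0+1$. Choose an integer $m\ge2$ so large that
\[
(1-\eta)^{-(m-1)}>(m\kappa_1)^{\alpha J},
\]
and set $\Lambda:=(m\kappa_1)^J$. Let $t$, $B$ and $K$ be as in the statement, and suppose for contradiction that $[K,K]\le U_{\Lambda t}$.

We next choose integers $t=r_0<r_1<\dots<r_J\le\Lambda t$ such that
\[
2\kappa_1r_{j-1}\le r_j\le m\kappa_1r_{j-1}\quad\text{and}\quad f(r_j-\kappa_1r_{j-1})\ge(1-\eta)f(r_j).
\]
Given $r_{j-1}$, consider the ratios $f(i\kappa_1r_{j-1})/f((i-1)\kappa_1r_{j-1})$ for $2\le i\le m$. Their product is at most $f(\Lambda t)/f(t)\le\Lambda^{\alpha}$, so one of them is at most $(1-\eta)\inv$. We take $r_j:=i\kappa_1r_{j-1}$ for such an $i$.

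For $0\le w\le r_{j-1}$, Lemma~\ref{lem:sylow}(1) now gives
\begin{equation}\label{eq:error}
\kappa_1w\le f(r_j)-f(r_j-\kappa_1w)\le\eta f(r_j).
\end{equation}
In view of \eqref{eq:delta}, when Lemma~\ref{lem:class} is applied with $w\le r_{j-1}$, the logarithm of the number of $M'$-conjugates of $u$ in $U/U_{r_j}$ is at least
\begin{equation}\label{eq:conjugates}
\tfrac1n\left(\delta_{r_j}(M)-2\eta f(r_j)\right).
\end{equation}

\begin{claim*}
For each $0\le i\le N$, there are subgroups $M_i\normal B_i\le P$ and indices $1\le a\le b\le J$ with $b-a=L_i$ such that, with $c:=(n+1)^i$,
\begin{enumerate}[(i)]
\item $\log|P:B_i|\le r_a$;
\item $\gamma_{c+1}(M_i)\le U_{r_b}$; and
\item $\delta_{r_j}(M_i)\ge\left(\frac1{2n}+i\eta\right)f(r_j)$ for $a\le j\le b$.
\end{enumerate}
\end{claim*}

For $i=0$, take $M_0:=K$, $B_0:=B$, $a:=1$ and $b:=J$. Only (iii) needs proof. Pick $u\in K\setminus U_1$ and apply Lemma~\ref{lem:class} with $M=B$ and $w=t$. The conjugates of $u$ that are counted all lie in $K$, and $\delta_{r_j}(B)\ge f(r_j)-t\ge(1-\eta)f(r_j)$. By \eqref{eq:conjugates},
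\[
\delta_{r_j}(K)\ge\tfrac1n(1-3\eta)f(r_j)\ge\tfrac1{2n}f(r_j).
\]

Suppose that the claim holds for some $i<N$. Put $L:=L_{i+1}$, so that $b-a=c(L+2)$. For $1\le l\le c+1$, put $e_l:=a+(l-1)(L+2)$. The inclusion $\gamma_l(M_i)\le U_{r_{e_l}}$ fails for $l=1$ by (iii), and it holds for $l=c+1$ by (ii). Choose $l\le c$ such that it fails for $l$ and holds for $l+1$, and write $e:=e_l$. We then have $e+L+2\le b$, and there is
\[
u\in M_i\setminus U_{r_e}\quad\text{with}\quad[u,M_i]\le U_{r_{e+L+2}}.
\]
Apply Lemma~\ref{lem:class} to $M_i$, $B_i$ and $u$ with $w=r_e$, and let $M_{i+1}\normal B_{i+1}$ be the resulting groups. We verify the claim for the indices $a':=e+1$ and $b':=e+L+1$.

Condition (i) holds since $\kappa_1r_e\le r_{e+1}$. By \eqref{eq:shift}, each of the $n+1$ factors of $M_{i+1}$ has class at most $c$ modulo $U_{r_b-\kappa r_e}$, and $r_b-\kappa r_e\ge r_{b'}$ since $b>b'>e$. Fitting's theorem thus gives (ii).

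For (iii), take $r=r_j$ with $a'\le j\le b'$. The subgroup $M_i\cap B_{i+1}$ of $M_{i+1}$ centralizes $u$ modulo $U_r$, and by \eqref{eq:error},
\[
\delta_r(M_i\cap B_{i+1})\ge\delta_r(M_i)-\eta f(r).
\]
The orbit-stabilizer theorem and \eqref{eq:conjugates} now yield
\[
\delta_r(M_{i+1})\ge\delta_r(M_i)+\tfrac1n\delta_r(M_i)-3\eta f(r)\ge\delta_r(M_i)+\eta f(r),
\]
where we use that $\frac1n\delta_r(M_i)\ge f(r)/(2n^2)=4\eta f(r)$. This proves the claim.

For $i=N$, condition (iii) gives $\delta_{r_a}(M_N)>f(r_a)$, which is impossible.
\end{proof}

\subsection{The derived series}

Put $\ell^*(r):=\max\{\ell(g)\mid|g|\le r\}$.

\begin{thm}\label{thm:slow}
Suppose that $G\in\Ss$ and that there is $\alpha>0$ with $F(R)\le R^{\alpha}$ for infinitely many $R$. Then there is $\epsilon>0$ such that $\ell^*(r)\ge\epsilon r$ for all $r\ge1$.
\end{thm}

\begin{proof}
The function $\ell^*$ is subadditive, so $\ell^*(r)/r$ converges to its infimum. Suppose for contradiction that this limit is zero.

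Let $\Lambda$ be given by Proposition~\ref{prop:nonabelian} for the exponent $2\alpha$, and fix an integer $m\ge2$ with $\Lambda^{m-2}>2\alpha\log\Lambda$. Call an integer $j\ge0$ \emph{good} if $t:=\Lambda^j$ satisfies
\[
f(\Lambda t)\le\Lambda^{2\alpha}f(t)\quad\text{and}\quad\ell^*(\Lambda^mt+1)\le t.
\]
The second condition holds for all large $j$.

Let $P^{(i)}$ be the $i$-th derived subgroup of $P$, and put $k_i:=\nu(P^{(i)})$. The sequence $(k_i)$ is non-decreasing, and $k_0=0$ by Lemma~\ref{lem:sylow}(1). It tends to infinity since each $P/(P\cap U_r)$ is solvable.

Let $j$ be good, put $t:=\Lambda^j$, and suppose that $k_i\le\Lambda^mt$. Apply Lemma~\ref{lem:sylow}(4) to $P^{(i)}$ to obtain $g$ with $|g|\le k_i+1$, and set
\[
K:=g\inv P^{(i)}g\quad\text{and}\quad B:=P\cap g\inv Pg.
\]
We have $P^{(i)}\le P\cap gUg\inv\le gPg\inv$, so $K\normal B$. Additionally, $K\nleq U_1$ and $\log|P:B|=\lambda(g\inv)\le\ell(g)\le t$. Proposition~\ref{prop:nonabelian} shows that $g\inv P^{(i+1)}g\nleq U_{\Lambda t}$, and \eqref{eq:shift} then gives
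\[
k_{i+1}\le k_i+\Lambda t.
\]
Any $\Lambda t$ consecutive integers in $[0,\Lambda^mt]$ therefore include some $k_i$. We conclude that for each good $j$, the interval $[\Lambda^{j+m-1},\Lambda^{j+m})$ contains at least $\Lambda^{m-2}$ of the $k_i$.

Now take a large $R$ with $F(R)\le R^{\alpha}$, and let $J$ be such that $\Lambda^J\le R<\Lambda^{J+1}$. We have $f(1)\ge1$ and $f(\Lambda^J)\le\Lambda^{\alpha(J+1)}$, so the first condition for goodness fails for at most $(J+1)/2$ values $j<J$. There are thus at least $J/2-O(1)$ good values $j\le J-m$, and
\[
|\{i\mid k_i<R\}|\ge\Lambda^{m-2}(J/2-O(1)).
\]
On the other hand, if $k_i<R$, then Hall's inequality applied to $P/(P\cap U_R)$ gives $2^i\le f(R)$. Hence,
\[
|\{i\mid k_i<R\}|\le1+\alpha(J+1)\log\Lambda.
\]
By the choice of $m$, these bounds are incompatible for large $J$.
\end{proof}

\section{Fast local growth}\label{sec:fast}

We now consider the random walk on the Cayley--Abels graph. If bounded harmonic functions are constant, then the walk produces a continuous family of almost invariant open subgroups. When $F$ grows quickly, Proposition~\ref{prop:isoperimetric} leaves no room for such a family.

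\subsection{Preliminaries}

Let $s_1,s_2,\dots$ be independent random elements of $\Sigma$, each distributed according to normalized Haar measure, and put $x_i:=s_1\cdots s_iU$. Then $(x_i)_{i\ge0}$ is a Markov chain on $G/U$ started at the vertex $U$. At each step it moves to a uniformly chosen vertex of the ball of radius one. We write $G_x$ for the stabilizer of a vertex $x$.

A function on $G/U$ is \defbold{harmonic} if its value at each vertex is the average of its values at the neighbors. The graph is \defbold{Liouville} if every bounded harmonic function is constant. The following goes back to Avez \cite{A74} in the case of Cayley graphs.

\begin{thm}[See {\cite{KW02}}]\label{thm:liouville}
A connected, locally finite, vertex-transitive graph of subexponential growth is Liouville.
\end{thm}

\begin{lem}\label{lem:path}
If the Cayley--Abels graph of $G\in\Ss$ is Liouville, then $\bigcap_{i\ge0}G_{x_i}=\triv$ almost surely.
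\end{lem}

\begin{proof}
For a trajectory $\omega=(x_i)$ of the chain, started at any vertex, put
\[
K_N(\omega):=\bigcap_{i\ge N}G_{x_i}\quad\text{and}\quad H(\omega):=\overline{\bigcup_{N\ge0}K_N(\omega)}.
\]
Let $O\subseteq G$ be compact and open. By compactness, $H(\omega)$ meets $O$ exactly when there is $N$ such that $O\cap G_{x_N}\cap\dots\cap G_{x_{N'}}\ne\emptyset$ for all $N'\ge N$. This event is measurable and shift-invariant, so its probability is a bounded harmonic function of the starting vertex. The function is constant, and it equals $0$ or $1$ by L\'evy's zero-one law.

There are countably many such sets $O$, and a closed subgroup is determined by the ones that it meets. There is thus a closed subgroup $H$ such that $H(\omega)=H$ almost surely, whatever the starting vertex. Since $H(g\omega)=gH(\omega)g\inv$, the subgroup $H$ is normal in $G$.

Suppose that $H=G$. The increasing union of the compact groups $K_N(\omega)$ is then dense, so some $K_N(\omega)$ contains a transversal. Lemma~\ref{lem:transversal}(1) gives $G=K_N(\omega)U$, but $G$ is not compact. Hence $H=\triv$, and $K_0(\omega)=\triv$ almost surely.
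\end{proof}

\subsection{Level subgroups}

The subgroups below are analogues of the level sets of a voltage on an electrical network. Informally, $Z_\tau$ is the part of $U$ that moves a long random path with probability at most $\tau$.

\begin{prop}\label{prop:levels}
Suppose that $\bigcap_{i\ge0}G_{x_i}=\triv$ almost surely. Then for every $r\ge2$, there are open normal subgroups $Z_\tau$ of $U$, indexed by $0<\tau\le1/2$, such that for all $\sigma<\tau$,
\[
Z_\sigma\le Z_\tau\le U_r\quad\text{and}\quad\log|Z_\sigma:Z_\sigma\cap Z_\tau^-|\le\frac{d\log d}{\tau-\sigma}.
\]
\end{prop}

\begin{proof}
Let $N$ be independent of the walk, with $\Pb(N=k)=\epsilon(1-\epsilon)^k$ for $k\ge0$, and put
\[
R:=G_{x_0}\cap G_{x_1}\cap\dots\cap G_{x_N}.
\]
By the hypothesis and compactness, we may fix $\epsilon\in(0,1)$ so small that $\Pb(R\le U_r)>1/2$. The distribution of $R$ is invariant under conjugation by $U$.

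Let $\mathcal{O}$ be the set of open normal subgroups of $U_1$. For $Z\in\mathcal{O}$, define
\[
\phi(Z):=\Eb\log|Z:Z\cap R|\quad\text{and}\quad\Phi_\tau(Z):=\phi(Z)+\tau\log|U_1:Z|.
\]
Since $|U:R|\le d^N$, we have
\begin{equation}\label{eq:phi_bound}
\phi(Z)\le\frac{1-\epsilon}{\epsilon}\log d.
\end{equation}
With $R':=R\cap U_1$, we can also write $\phi(Z)=\Eb\log|ZR':R'|$. For $Y,Z\in\mathcal{O}$,
\[
|YZR':YR'|=|ZR':ZR'\cap YR'|\le|ZR':(Y\cap Z)R'|,
\]
and taking expectations of logarithms gives
\begin{equation}\label{eq:submodular}
\phi(YZ)+\phi(Y\cap Z)\le\phi(Y)+\phi(Z).
\end{equation}
The same inequality holds for $\Phi_\tau$.

We now define $Z_\tau$. Choose $k\ge1$ with $\Pb(N>k)<\tau$. If $N\le k$, then $U_k\le R'$, so
\[
\phi(ZU_k)-\phi(Z)\le\Pb(N>k)\log|ZU_k:Z|.
\]
Hence $\Phi_\tau(ZU_k)<\Phi_\tau(Z)$ unless $Z\ge U_k$. The function $\Phi_\tau$ therefore attains its minimum on $\mathcal{O}$, and it does so at finitely many subgroups. By \eqref{eq:submodular}, a product of minimizers is a minimizer. Let $Z_\tau$ be the largest minimizer. It is normal in $U$, because $\Phi_\tau$ is invariant under conjugation by $U$.

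If $R\le U_r$, then $Z_\tau\cap R=(Z_\tau\cap U_r)\cap R$. It follows that
\[
\phi(Z_\tau)-\phi(Z_\tau\cap U_r)\ge\Pb(R\le U_r)\log|Z_\tau:Z_\tau\cap U_r|.
\]
As $\Pb(R\le U_r)>\tau$, minimality forces $Z_\tau\le U_r$.

Next take $\sigma<\tau$ and $Y\in\mathcal{O}$, and put $a:=\log|Z_\sigma:Z_\sigma\cap Y|=\log|YZ_\sigma:Y|$. The minimality of $Z_\sigma$ gives $\phi(Z_\sigma)-\phi(Z_\sigma\cap Y)\le\sigma a$, so $\phi(YZ_\sigma)\le\phi(Y)+\sigma a$ by \eqref{eq:submodular}. Therefore $\Phi_\tau(Z_\tau)\le\Phi_\tau(YZ_\sigma)\le\Phi_\tau(Y)-(\tau-\sigma)a$. That is,
\begin{equation}\label{eq:convex}
(\tau-\sigma)\log|Z_\sigma:Z_\sigma\cap Y|\le\Phi_\tau(Y)-\Phi_\tau(Z_\tau).
\end{equation}
Taking $Y=Z_\tau$ shows that $Z_\sigma\le Z_\tau$.

Finally, let $S$ be a transversal. For $s\in S$, the group $sZ_\tau s\inv$ lies in $U_1$ since $Z_\tau\le U_2$, and it is normalized by $sUs\inv\ge U_1$. It thus belongs to $\mathcal{O}$, and by unimodularity it has the same index in $U_1$ as $Z_\tau$.

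If $N=0$, then $R=U$. Conditioned on $N\ge1$, we have $R=U\cap s_1R^*s_1\inv$, where $R^*$ has the original distribution of $R$ and is independent of $s_1$. In that case,
\[
|Z_\tau:Z_\tau\cap R|=|s_1\inv Z_\tau s_1:s_1\inv Z_\tau s_1\cap R^*|.
\]
The coset $s_1\inv U$ is uniformly distributed in $\Sigma/U$, hence
\[
\phi(Z_\tau)=\frac{1-\epsilon}{d}\sum_{s\in S}\phi(sZ_\tau s\inv).
\]
Together with \eqref{eq:phi_bound}, this gives
\[
\sum_{s\in S}\left(\Phi_\tau(sZ_\tau s\inv)-\Phi_\tau(Z_\tau)\right)=\frac{d\epsilon}{1-\epsilon}\,\phi(Z_\tau)\le d\log d.
\]
Summing \eqref{eq:convex} over $Y=sZ_\tau s\inv$ for $s\in S$ completes the proof.
\end{proof}

\subsection{Bounded harmonic functions}

\begin{thm}\label{thm:fast}
Suppose that $G\in\Ss$ and that there is $\alpha>2$ with $F(r)\ge r^{\alpha}$ for all large $r$. Then the Cayley--Abels graph is not Liouville.
\end{thm}

\begin{proof}
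Suppose for contradiction that the graph is Liouville. Fix a large $r$. By Lemma~\ref{lem:path}, we may take subgroups $Z_\tau\le U_r$ as in Proposition~\ref{prop:levels}. The positive constants $c_1,c_2,c_3$ below do not depend on $r$.

Set $\tau_0:=1/2$. As long as $\tau_i>0$, define
\[
Y_i:=Z_{\tau_i},\quad b_i:=\partial(Y_i),\quad\text{and}\quad\tau_{i+1}:=\tau_i-\frac{2d\log d}{b_i}.
\]
If $\tau_{i+1}>0$, then $\log|Y_{i+1}Y_i^-:Y_i^-|\le b_i/2$ by Proposition~\ref{prop:levels}, so
\begin{equation}\label{eq:step}
\log|Y_i:Y_{i+1}Y_i^-|\ge b_i/2.
\end{equation}

Fix $k$ with $\tau_k>0$. Put $\nu:=\nu(Y_k)\ge r$, and let $C$ be given by Proposition~\ref{prop:isoperimetric} for $Y_k$. We bound the index of $C$ from below in two ways. First, $C\le U_\nu$, so $\nu^{\alpha}\le F(\nu)\le\kappa_0\nu b_k$. Thus,
\begin{equation}\label{eq:depth}
r^{\alpha-1}\le\nu^{\alpha-1}\le\kappa_0b_k.
\end{equation}
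Second, $C\cap Y_i\le Y_i^-$ for $i<k$, so by \eqref{eq:step},
\[
\log|CY_i:CY_{i+1}|=\log|Y_i:(C\cap Y_i)Y_{i+1}|\ge b_i/2.
\]
Writing $B_k:=b_0+\dots+b_{k-1}$, we obtain $B_k\le2\log|U:C|\le2\kappa_0\nu b_k$. Using \eqref{eq:depth} to eliminate $\nu$, we find that
\begin{equation}\label{eq:recursion}
b_k\ge c_1B_k^{1-1/\alpha}.
\end{equation}

For $k\ge1$, the number $y:=B_k^{1/\alpha}$ is at least $1$. By \eqref{eq:recursion} and concavity,
\[
B_{k+1}^{1/\alpha}\ge y(1+c_1/y)^{1/\alpha}\ge y+(1+c_1)^{1/\alpha}-1.
\]
Hence $B_k\ge(c_2k)^{\alpha}$. Combining this with \eqref{eq:depth} and \eqref{eq:recursion}, we deduce that
\[
b_k\ge c_3\max\{k,r\}^{\alpha-1}
\]
whenever $\tau_k>0$.

Since $\alpha>2$, the sum $\sum_{k\ge0}\max\{k,r\}^{1-\alpha}$ tends to zero as $r\to\infty$. If $r$ is large enough, it follows by induction that $\tau_k>1/4$ for all $k$. The sequence $(Y_k)$ is then infinite, and it is strictly decreasing by \eqref{eq:step}. All of its terms lie between the open subgroup $Z_{1/4}$ and $U$, which is impossible.
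\end{proof}

\section{Growth and chief factors}

We now combine the previous two sections and draw the consequences for groups of subexponential growth.

\subsection{Simple groups}

\begin{thm}\label{thm:main}
Every non-discrete, compactly generated, topologically simple \tdlc group has exponential growth.
\end{thm}

\begin{proof}
If $F(r)\le r^3$ for infinitely many $r$, then Theorem~\ref{thm:slow} and \eqref{eq:ell} give $\beta(r)\ge2^{\epsilon r}$ for all $r$. Otherwise $F(r)\ge r^3$ for all large $r$. The Cayley--Abels graph is then not Liouville by Theorem~\ref{thm:fast}, so it has exponential growth by Theorem~\ref{thm:liouville}.
\end{proof}

\subsection{Chief factors}

A \defbold{chief factor} of a topological group $G$ is a quotient $K/L$, where $L<K$ are closed normal subgroups of $G$ with no closed normal subgroup of $G$ strictly between them. Chief factors are topologically characteristically simple. We require two structure theorems.

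\begin{thm}[Reid--Wesolek; see {\cite[Theorem 7.5]{RW}}]\label{thm:series}
A compactly generated locally compact group $G$ has a finite series of closed normal subgroups from $\triv$ to $G$ in which every factor is compact, discrete, or a chief factor of $G$.
\end{thm}

\beg{thm}[Caprace--Monod \cite{CM11}; see {\cite[Theorem 2.5]{CW21}}]\label{thm:charsimple}
A compactly generated, topologically characteristically simple \tdlc group that is neither compact nor discrete has a closed normal subgroup belonging to $\Ss$.
\end{thm}

The next corollary is immediate from Theorems~\ref{thm:main} and \ref{thm:charsimple} and Lemma~\ref{lem:transversal}(2).

\begin{cor}\label{cor:chief}
Let $G$ be a compactly generated \tdlc group of subexponential growth. Then no quotient of a closed subgroup of $G$ belongs to $\Ss$, and every compactly generated chief factor of $G$ is compact or discrete.
\end{cor}

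\begin{cor}\label{cor:quotient}
A non-compact, compactly generated \tdlc group $G$ of subexponential growth has an infinite discrete quotient.
\end{cor}

\begin{proof}
Take a series $(G_i)$ as in Theorem~\ref{thm:series}, and let $G_i$ be its first cocompact term. Passing to $G/G_{i-1}$, we may assume that $G_{i-1}=\triv$. The group $G_i$ is compactly generated and non-compact, so it is discrete by Corollary~\ref{cor:chief}.

A finitely generated discrete normal subgroup has open centralizer, so $G_i$ centralizes some compact open subgroup $V$. The normalizer of $V$ contains $G_iV$ and hence has finite index. The intersection of the conjugates of $V$ is thus a compact open normal subgroup of the non-compact group $G$.
\end{proof}

For chief factors that are not compactly generated, the classification in \cite{RW} applies. We use the terminology of that paper for the rest of this subsection.

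\begin{prop}\label{prop:remaining}
Let $G$ be a second countable, compactly generated \tdlc group of subexponential growth. Every chief factor of $G$ with decomposition rank greater than $\omega+1$ is a quasi-product of copies of a topologically simple group that is not compactly generated.
\end{prop}

\begin{proof}
Passing to a quotient, we may assume that the chief factor is a closed normal subgroup $N$. By \cite[Theorem 8.21]{RW}, either $N$ is a quasi-product of copies of a topologically simple group of rank greater than $\omega+1$, or $N$ is of stacking type. In the first case the simple group is not discrete, and Corollary~\ref{cor:chief} applies.

Suppose that $N$ is of stacking type. By \cite[Proposition 8.17 and Theorem 8.20]{RW}, there are a robust chief block of $N$, with centralizer $A$ in $N$, and an element $g\in G$ such that $A<gAg\inv$. Put $A_j:=g^jAg^{-j}$. The factor $A_1/A_0$ covers a robust block, so it is not compact. By \eqref{eq:ell} and M\"oller's formula \cite{M02}, both $g$ and $g\inv$ have scale one, so $g$ normalizes a compact open subgroup $V$ of $G$.

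Choose $a\in A_1\setminus(V\cap A_1)A_0$ and put $a_j:=g^jag^{-j}$. The products $a_{k-1}^{e_{k-1}}\cdots a_0^{e_0}$ with $e_j\in\{0,1\}$ have word length $O(k)$. Let $y$ and $z$ be two of these products, and let $j$ be the largest index at which their exponents differ. Then $y\inv z\in a_j^{\pm1}A_j$, so $y\inv z\notin V$. The products thus lie in $2^k$ distinct cosets of $V$, contrary to subexponential growth.
\end{proof}

A compactly generated non-elementary group has a non-elementary chief factor, by Theorem~\ref{thm:series}. Wesolek's problem is therefore reduced to the following question, which we have not been able to answer.

\begin{quest}\label{qu:remaining}
Can the simple group in Proposition~\ref{prop:remaining} be non-elementary?
\end{quest}

\subsection{Application: commensurated subgroups}

\begin{cor}\label{cor:commensurated}
Let $\Gamma$ be a finitely generated group of subexponential growth, and let $\Delta$ be a commensurated subgroup of infinite index. Then $\Gamma$ has a normal subgroup $N$ of infinite index such that $|\Delta:\Delta\cap N|$ is finite. In particular, if $\Gamma$ is just infinite, then $\Delta$ is finite.
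\end{cor}

\begin{proof}
Let $G$ be the closure of the image of $\Gamma$ in $\mathrm{Sym}(\Gamma/\Delta)$, and let $U$ be the stabilizer of the point $\Delta$. The orbits of $\Delta$ on $\Gamma/\Delta$ are finite, so $U$ is a compact open subgroup. The \tdlc group $G$ is therefore compactly generated, and it is not compact since $G/U$ is infinite.

The image of $\Gamma$ is dense, so it contains a transversal. By Lemma~\ref{lem:transversal}(1), the group $G$ has subexponential growth. Corollary~\ref{cor:quotient} now provides an open normal subgroup $O$ of infinite index in $G$. Its preimage $N$ in $\Gamma$ has infinite index, and $|\Delta:\Delta\cap N|\le|U:U\cap O|<\infty$.
\end{proof}

\end{document}
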